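\documentclass[10pt, a4paper, oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\SLZ}{\mathrm{SL}(2,\Z)}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\boZ}{\mathcal{Z}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
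\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Uniform spectral gaps in moduli space]
{Uniform spectral gaps for families of algebraic measures in moduli space, and expansion properties of torus covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avila and Gou\"ezel proved that every algebraic $\SL$-invariant measure on a moduli space of flat surfaces has a spectral gap, and left open whether the gap is uniform in a fixed moduli space. We prove uniformity for two kinds of infinite families. The first consists, in any genus, of all orbit closures in the principal stratum that are unions of isoperiodic leaves, with all their congruence covers. The second consists of all Teichm\"uller curves in an orbit closure of complex dimension three. This gives two families of expanders: the Hurwitz graphs of simple covers of a torus by surfaces of fixed genus, and the finite orbits of the affine group of any square-tiled surface.
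\end{abstract}

\maketitle

\section{Introduction}

An action of $\SL$ on a congruence quotient of a semisimple group may have infinitely many closed orbits, but they all mix at a common exponential rate. Indeed, each of them is itself a congruence quotient, and Selberg's theorem \cite{Sel} and its extensions keep the first eigenvalue of the Laplacian away from $0$. This is an arithmetic phenomenon: it fails for general finite covers of the modular surface.

The action of $\SL$ on a stratum of abelian differentials is not homogeneous, but its orbit closures and ergodic measures are algebraic, by work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}. Each orbit closure $\boN$ carries a foliated Laplacian. Let $\lambda_1(\boN)$ be the bottom of its spectrum on functions of zero average. Avila and Gou\"ezel \cite{AG} proved that the spectrum below $1/4$ is discrete, so that $\lambda_1(\boN)>0$. (For Masur--Veech measures, positivity goes back to \cite{AGY,AR}.) They observed that $\lambda_1$ can be arbitrarily small if the genus is allowed to grow, see also \cite{MWS}, and raised the question of a uniform bound in a fixed moduli space. The question is taken up again in \cite{Mat}.

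Eskin, Filip and Wright \cite{EFW} have described the infinite families for which this question arises. Apart from eigenform loci, which are confined to finitely many orbit closures of rank two, they consist of branched covers of tori. A locus of torus covers can become complicated in two ways: the degree can grow, or the branch points can be subjected to conditions of growing complexity, such as torsion conditions of high order. Our main theorem treats a case of each kind. Call an orbit closure \emph{saturated} if it is stable under all deformations that preserve the absolute periods.

\begin{mainthm}
\leavevmode
\begin{itemize}
\item[(A)] For every $g\geq 2$ there is $\epsilon_g>0$ such that $\lambda_1\geq \epsilon_g$ for every saturated orbit closure in the principal stratum of genus $g$, and for all its congruence covers.
\item[(B)] For every orbit closure $\boM$ of complex dimension three there is $\epsilon_\boM>0$ such that $\lambda_1\geq\epsilon_\boM$ for every closed orbit in $\boM$.
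\end{itemize}
\end{mainthm}

Part (A) applies to the Hurwitz loci of covers of tori of degree $n$, which equidistribute in the stratum as $n\to\infty$. As far as we know, no infinite family of orbit closures that is dense in a stratum of genus at least three was previously known to have a uniform gap. In genus two, by McMullen's classification \cite{McM07}, we obtain a uniform gap for all ergodic measures that are not carried by a closed orbit. The closest earlier result is due to Magee \cite{Mag}. It gives a uniform gap for the congruence covers of one Masur--Veech measure, at levels coprime to a fixed integer. In (A), the measure varies and the level is unrestricted.

Three is the smallest dimension in which an orbit closure can contain infinitely many closed orbits. When $\boM$ is the space of tori with two marked points, (B) is the qualitative form of Selberg's theorem for $\Gamma_1(N)$. In general the closed orbits are covers of bounded degree of modular curves, but this does not give a gap, since a double cover of an expander may be almost disconnected. Their Veech groups need not be congruence groups, and the symmetries of the modular curves do not in general lift to them. Hence there is no a priori reason for eigenvalues to have high multiplicity, which is the usual source of uniformity.

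\medskip

We do not settle the question of Avila and Gou\"ezel in full. The constant in (B) depends on $\boM$, and nothing is proved about closed orbits whose degree over the torus of absolute periods tends to infinity. In particular, McMullen's expander conjecture for square-tiled surfaces in $\boH(2)$ (see \cite{JM}) is not addressed. Our constants are not effective.

\section{Statements of results}

Fix a closed surface $S$ of genus $g\geq2$, and a connected component $\boH$ of a stratum of abelian differentials of area one on $S$. Write $G=\SL$. By \cite{EM,EMM}, the ergodic $G$-invariant probability measures on $\boH$ are the Lebesgue measures $\mu_\boN$ of the orbit closures $\boN$. There are countably many of them, and the cone over $\boN$ is linear in period coordinates. The \emph{dimension} of $\boN$ is the complex dimension of this cone. Its \emph{rank} is half the dimension of the image of its tangent space in absolute cohomology.

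Let $\tilde\boH$ be the manifold of surfaces in $\boH$ endowed with a symplectic basis of their integral homology. The group $\Gamma=\Sp(2g,\Z)$ acts on it, with quotient $\boH$. We denote by $\tilde\boN$ the preimage of $\boN$, and put $\boN(q)=\Gamma(q)\backslash\tilde\boN$, where $\Gamma(q)$ is the principal congruence subgroup of level $q\geq1$. This cover may be disconnected. We define $\lambda_1(\boN(q))$ as the bottom of the spectrum of the foliated Laplacian on the $\SO$-invariant functions that are orthogonal to the $G$-invariant ones. For a sequence of such spaces, $\lambda_1$ tends to $0$ if and only if there are unit vectors $f_i$, orthogonal to the invariant functions, with $\norm{f_i\circ h-f_i}\to0$ for all $h\in G$. They can then be chosen so that the convergence is uniform on compact sets.

The classes of the real and imaginary parts of the differential define a submersion
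\[
\Per:\tilde\boH\to\Omega=\{(a,b)\in H^1(S;\R)^2 : \langle a,b\rangle=1\},
\]
equivariant under $\Gamma\times G$. The \emph{isoperiodic leaves} are the images in $\boH$ of the connected components of its fibers. An orbit closure is saturated if it is a union of leaves. Equivalently, its tangent space contains the kernel of the map from relative to absolute cohomology.

\begin{thm}\label{thm_principal}
If $\boH=\boH(1,\dots,1)$, there is $\epsilon>0$ such that $\lambda_1(\boN(q))\geq\epsilon$ for all saturated orbit closures $\boN\subset\boH$ and all $q\geq1$.
\end{thm}

In other strata, the same proof gives the following.

\begin{thm}\label{thm_other}
Assume that $g\geq3$ and that $\Per^{-1}(p)$ is connected for Lebesgue almost every $p\in\Omega$. There are $\epsilon>0$ and a finite union $\boB$ of proper orbit closures such that $\lambda_1(\boN(q))\geq\epsilon$ for all saturated orbit closures $\boN\not\subset\boB$ and all $q\geq1$.
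\end{thm}

Winsor \cite{Win} has verified this connectedness assumption for a large class of components with at least two zeros.

Theorem \ref{thm_principal} has a combinatorial consequence. Let $X_{g,n}$ be the set of tuples $(\alpha,\beta,t_1,\dots,t_{2g-2})$ generating the symmetric group $S_n$, up to simultaneous conjugation, such that the $t_j$ are transpositions and $[\alpha,\beta]=t_1\cdots t_{2g-2}$. The mapping class group of the torus with $2g-2$ unordered marked points acts on $X_{g,n}$. This action is transitive, by \cite{GK}.

\begin{cor}\label{cor_hurwitz}
For fixed $g$, and a fixed finite generating set of the mapping class group, the Schreier graphs on $X_{g,n}$, $n\geq3$, form a family of expanders.
\end{cor}

We turn to part (B). It rests on the following theorem, which applies in particular to the affine group of any square-tiled surface of genus at least two.

\begin{thm}\label{thm_orbits}
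Let $L$ be a closed connected translation surface that is a branched cover of a flat torus. Let $\Lambda$ be a group of orientation-preserving affine automorphisms of $L$, such that the derivative $\Lambda\to G$ has finite kernel and its image is a lattice. Then the Schreier graphs of the finite orbits of $\Lambda$ in $L$ form a family of expanders.
\end{thm}

\begin{thm}\label{thm_three}
If $\boM$ is an orbit closure of dimension three, there is $\epsilon>0$ such that $\lambda_1(\boN)\geq\epsilon$ for all closed orbits $\boN\subset\boM$.
\end{thm}

\smallskip
\emph{Notations.}
We write $g_t=\mathrm{diag}(e^t,e^{-t})$, $e(x)=e^{2\pi i x}$ and $\T^2=\R^2/\Z^2$. The transpose of a matrix $h$ is $h^T$, and $\norm{h}$ is its operator norm. The symbol $\E$ denotes an average over a finite set. Positive constants $C$ and $c$ may differ from one occurrence to the next.

\smallskip
\emph{Sketch of the proof.}
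For (A), suppose that $f_i$ is an almost invariant function on $\boN_i$. Locally, $G$ and the isoperiodic deformations in one direction generate an action of $G\ltimes\R^2$. This action is not global, because zeros collide. However, the classical proof of relative property $(T)$ \cite{Kaz,Mar73,Bur} can be localized to high frequencies, where only small translations matter. (A related high frequency argument is used in \cite{DD}.) It follows that $f_i$ is almost constant along isoperiodic leaves.

Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that the fibers of $\Per$ are connected, so $f_i$ is almost a function of the periods. We can therefore move it to the homogeneous space $\Gamma\backslash\Sp(2g,\R)$, where uniform gaps are known. This homogeneous model comes from \cite{Kap,McM14,CDF}, where it is used to study ergodicity and closures of leaves. The new point is that it also controls the spectrum of the $G$-action, although the two $G$-actions differ.

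For (B), we study the functions on the preimage in $L$ of the $N$-torsion points of a torus. We have to bound their correlations under matrices $\gamma$ of norm slightly larger than $N$. Such a matrix permutes the sheets of $L$ in a way that we cannot describe. By van der Corput's inequality, we replace this permutation by the holonomy along a straight segment, whose length is only a small power of $N$. This is similar in spirit to the removal of digits in \cite{MR}. The holonomies vary slowly on the torus and can be expanded in Fourier series. The nonzero modes are controlled by Parseval's identity. The zero mode does not involve $N$, and we control it by applying the theorem of Avila and Gou\"ezel to $L$ with four marked points.

\medskip

Section \ref{sec_hom} describes the homogeneous model, Section \ref{sec_almost} studies almost invariant functions, and Section \ref{sec_A} proves (A). The last two sections are independent of these. Section \ref{sec_hol} estimates the zero mode, and Section \ref{sec_B} proves (B).

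\section{Periods and homogeneous measures}\label{sec_hom}

\subsection{The homogeneous model}

The group $\GG=\Sp(2g,\R)$ acts transitively on $\Omega$. Fix $p_0\in\Omega$ and put $\pi(y)=yp_0$ for $y\in\GG$. The stabilizer of $p_0$ is $H_0\simeq\Sp(2g-2,\R)$, and the stabilizer of the plane that it spans is $H\simeq G\times H_0$. Right multiplication by $H$ projects under $\pi$ to the action of $G$ on $\Omega$. Thus the orbits of $\Gamma\times G$ in $\Omega$ correspond to the orbits of $H$ in $\Gamma\backslash\GG$.

The group $H$ is generated by unipotent elements. It is maximal among connected proper subgroups of $\GG$, because it acts irreducibly on the quotient $\R^2\otimes\R^{2g-2}$ of the Lie algebras. By Ratner's theorem \cite{Rat}, each of its orbits is either dense, or closed and of finite volume.

In the second case the corresponding conjugate of $H$ is defined over $\Q$, by Borel's density theorem. The Galois group then permutes its two invariant subspaces. So either the plane is rational, or $g=2$ and the plane is conjugate to its symplectic complement over a real quadratic field $F$. The corresponding $\Q$-groups are $\mathrm{SL}_2\times\Sp_{2g-2}$ and the restriction of scalars of $\mathrm{SL}_2$ from $F$ to $\Q$. Conversely, a rational plane gives a closed orbit.

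We say that a nonzero Radon measure $\tau$ on $\Omega$ is \emph{homogeneous} if it is $\GG$-invariant, or if it is an invariant measure on a closed orbit of $\Gamma\times G$. Integrating a fixed Haar measure of $H_0$ against $\tau$ gives a measure $\nu_\tau$ on $\GG$. It induces a finite $H$-invariant measure on $\Gamma\backslash\GG$, denoted in the same way.

It will be convenient to view functions on a cover of level $q$ as $\Gamma$-equivariant maps with values in $E_q=\ell^2(\Gamma/\Gamma(q))$. The pointwise norm of such a map is $\Gamma$-invariant.

\begin{prop}\label{prop_ambient}
There are a constant $C_0$ and a probability measure $m_H$ on $H$, depending only on $g$, with the following property. Let $\tau$ be homogeneous, and let $F:\GG\to E_q$ be equivariant and square integrable on $(\Gamma\backslash\GG,\nu_\tau)$. Its projection $\bar F$ on the $H$-invariant vectors satisfies
\[
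\|F-\bar F\|^2\leq C_0^2\int\norm{F(\cdot\, h)-F}^2\dd m_H(h).
\]
\end{prop}

\begin{proof}
We have to show that the direct sum of all these representations of $H$, with their invariant vectors removed, has no almost invariant vector.

If $\tau$ is $\GG$-invariant, the representation is the restriction of a representation of $\GG$ without invariant vectors. Since $\GG$ is simple of rank at least two, a fixed tensor power of it embeds in a multiple of the regular representation \cite{Cow}. The same then holds for $H$, which is not amenable.

Otherwise, we have a finite sum of spaces $L^2_0(\Lambda\backslash H)$, where $\Lambda$ is a congruence lattice in one of the two $\Q$-groups above. For the first group, $\Lambda$ contains a product of congruence subgroups of the factors. Each factor has a uniform gap, by \cite{Sel} for $\mathrm{SL}_2$ and by property $(T)$ for $\Sp_{2g-2}$ with $g\geq3$. For the second group, the bound of Gelbart and Jacquet \cite{GJ} is uniform in the field and in the level.
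\end{proof}

\subsection{Transverse measures}

Let $\mathcal R$ be the kernel of the map from real relative cohomology to absolute cohomology. It has a canonical volume element. The fibers of $\Per$ are locally modeled on $\R^2\otimes\mathcal R$, so they carry a Lebesgue measure, preserved by $\Gamma\times G$. Integrating it against $\tau$ gives an invariant Radon measure $\mu_\tau$ on $\tilde\boH$.

We say that a homogeneous measure $\tau$ is a \emph{transverse measure} for a saturated orbit closure $\boN$ if the restriction of $\mu_\tau$ to $\tilde\boN$ is the lift of $\mu_\boN$. The component $\boH$ has a transverse measure. So does every saturated $\boN$ such that $\Per(\tilde\boN)$ is a closed orbit. In both cases $\mu_\tau$ is invariant and in the Lebesgue class of $\tilde\boN$, so by ergodicity it is enough to normalize $\tau$.

\begin{lem}\label{lem_transverse}
In the principal stratum, every nonempty fiber of $\Per$ is connected, and every saturated orbit closure has a transverse measure.
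\end{lem}

\begin{proof}
The main theorem of \cite{CDF} states that the period map has connected fibers on the space of all nonzero holomorphic forms on homologically marked curves of genus $g$. These fibers are complex manifolds. Forms with a multiple zero make up an analytic subset, whose removal does not disconnect them.

Let $x\in\tilde\boN$ project to a point with dense orbit in $\boN$, and let $O$ be the orbit of $\Per(x)$ under $\Gamma\times G$. By connectedness, $\tilde\boN$ contains $\Per^{-1}(O)$. If $O$ is dense, then $\boN=\boH$ since $\Per$ is open. If $O$ is closed, then $\tilde\boN=\Per^{-1}(O)$.
\end{proof}

The proof shows that the saturated orbit closures in the principal stratum are the stratum itself, the Hurwitz loci and, in genus two, the eigenform loci. This classification is contained in \cite{CDF}.

A \emph{box} is an open set $U\simeq B\times D$, relatively compact in a period chart of $\tilde\boH$, of the following form. The set $B$ is open in $\Omega$, the first projection is $\Per$, and $D\subset\R^2\otimes\mathcal R$ is a product of squares with respect to a basis of $\mathcal R$. On a box, $\mu_\tau=\tau\otimes\Leb$. For a function $f$ on $U$, we denote by $f_U$ the function on $B$ obtained by averaging over $D$.

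\section{Almost invariant functions}\label{sec_almost}

Let $\boN_i$ be saturated orbit closures, with measures $\mu_i$. By \cite[Theorem 2.3]{EMM}, after passing to a subsequence, $\mu_i$ converges to the measure $\mu$ of an orbit closure $\boN$ that contains all the $\boN_i$. It is again saturated, as one sees on tangent spaces.

In this section, we assume that this convergence holds. We consider equivariant maps $f_i:\tilde\boN_i\to E_{q_i}$ such that
\begin{equation}\label{eq_almost}
\int_\boH|f_i|^2\dd\mu_i=1,\qquad \norm{f_i\circ h-f_i}\to0\quad\text{locally uniformly in }h\in G.
\end{equation}

\subsection{Recurrence}

\begin{lem}\label{lem_mass}
The probability measures $|f_i|^2\mu_i$ converge to $\mu$.
\end{lem}

\begin{proof}
Write $\omega_i=|f_i|^2\mu_i$. By \eqref{eq_almost}, $h_*\omega_i-\omega_i\to0$ in total variation, locally uniformly in $h$.

Let $\boM$ be empty, or an orbit closure properly contained in $\boN$. For large $i$ it does not contain $\boN_i$, so $\omega_i(\boM)=0$. By \cite[Proposition 2.13]{EMM}, there is an $\SO$-invariant function $V:\boH\setminus\boM\to[1,\infty)$ with the following properties. Its sublevel sets are relatively compact in $\boH\setminus\boM$. The ratio $V(hx)/V(x)$ is bounded for $h$ in compact sets. Finally, for some $t$ and $b$,
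\[
\int V(hx)\dd m(h)\leq V(x)/4+b,
\]
where $m$ is the bi-invariant probability measure on $\SO g_t\SO$.

Fix $M>0$ and put $\beta(h,x)=\log(V(hx)+M)-\log(V(x)+M)$. This function is bounded for $h$ in the support of $m$, and $\beta(h,x)=-\beta(h^{-1},hx)$. Since $m$ is symmetric and $\omega_i$ is almost invariant, $\iint\beta\dd m\dd\omega_i\to0$. On the other hand, by Jensen's inequality,
\[
\int\beta(h,x)\dd m(h)\leq\frac{b-3V(x)/4}{V(x)+M}\leq\frac bM-\frac38\,1_{\{V\geq M\}}(x).
\]
Hence $\limsup\omega_i\{V\geq M\}\leq 3b/M$.

It follows that every limit point of $(\omega_i)$ is an invariant probability measure on $\boN$, giving no mass to proper orbit closures. These are countable, so all its ergodic components are equal to $\mu$.
\end{proof}

\subsection{Invariance along the leaves}

\begin{prop}\label{prop_leaves}
For every box $U$, we have $\int_U|f_i-(f_i)_U\circ\Per|^2\dd\mu_i\to0$.
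\end{prop}

\begin{proof}
We work in the finite cover of $\boH$ in which the zeros are labeled and a level three structure is given. This is a manifold, and $f_i$ is a section of a flat unitary bundle on it. We normalize the lift of $\mu_i$ to have mass one.

Fix a nonzero $r\in\mathcal R$. For $v\in\R^2$, write $x+v$ for the deformation of $x$ along the segment with direction vector $v\otimes r$ in period coordinates. It is defined whenever $x$ has no saddle connection parallel to $v$ (see \cite{BSW}), hence almost everywhere. It preserves $\mu_i$, and $h(x+v)=hx+hv$. Let $T_v$ be the associated unitary operator. We will prove that
\begin{equation}\label{eq_Tv}
\norm{T_vf_i-f_i}\to0\quad\text{uniformly for bounded }v.
\end{equation}
This implies the proposition. Indeed, the variance of a function on a product of squares is at most the sum of its mean variances in each square, and these are controlled by \eqref{eq_Tv} for $r$ in a basis of $\mathcal R$.

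\smallskip
\emph{First step: a measure on frequencies.}
The group $G$ preserves no probability measure on the circle of rays in $\R^2$. By the Hahn--Banach theorem, there are finitely many $h_l\in G$, and smooth real functions $a_l$ on $\R^2\setminus\{0\}$, homogeneous of degree zero, such that
\begin{equation}\label{eq_paradox}
\sum_l(a_l\circ h_l^T-a_l)\geq1.
\end{equation}

Let $\varphi$ be a section supported in a small ball. We read it in period coordinates and in a flat trivialization, and extend it by zero. In these coordinates $\mu_i$ is a sum of Lebesgue measures on sets invariant under translation by $\R^2\otimes r$. So we get a genuine unitary representation of $\R^2$. Let $\sigma[\varphi]$ be the spectral measure of $\varphi$, and write $a(\partial)$ for the Fourier multiplier with symbol $a$. Thus $\int a\dd\sigma[\varphi]=\langle a(\partial)\varphi,\varphi\rangle$.

Fix $\eta>0$. By Lemma \ref{lem_mass}, there is a compact set $K$ with $\norm{f_i}_{L^2(K^c)}\leq\eta$ for all $i$. Choose finitely many smooth real functions $\chi_j$ such that $\sum\chi_j^2\leq1$, with equality on $K$. We take their supports so small that, whenever two of the supports of the functions $\chi_j$ and $\chi_j\circ h_l$ meet, they lie in a common ball on which period coordinates are defined. Put
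\[
\sigma_i=\sum_j\sigma[\chi_jf_i].
\]
This measure has mass between $1-\eta^2$ and $1$. Below, $C_\eta$ may depend on all these choices, but not on $i$, while $C$ depends only on \eqref{eq_paradox}.

\smallskip
\emph{Second step: for $h=h_l$ and every bounded Lipschitz function $a$,}
\begin{equation}\label{eq_sigma}
\Bigl|\int a\circ h^T\dd\sigma_i-\int a\dd\sigma_i\Bigr|\leq(2\eta+o(1))\norm{a}_\infty+C_\eta\Lip(a).
\end{equation}
Let $\chi_k'=\chi_k\circ h$. By a linear change of variables, $\sum_k\sigma[\chi'_k\cdot f_i\circ h]$ is the image of $\sigma_i$ under $h^T$. By \eqref{eq_almost}, it differs from $\sigma_i'=\sum_k\sigma[\chi_k'f_i]$ by $o(1)$ in total variation. It remains to compare $\sigma_i$ with $\sigma_i'$.

For a smooth compactly supported function $\chi$ on $\R^2$, the commutator of $a(\partial)$ with multiplication by $\chi$ has norm at most $\Lip(a)\int|\xi||\hat\chi(\xi)|\dd\xi$. We apply this on each translate of $\R^2\otimes r$, and get
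\[
\int a\dd\sigma[\chi_j\chi_k'f_i]=\bigl\langle a(\partial)(\chi_jf_i),(\chi_k')^2\chi_jf_i\bigr\rangle+O(C_\eta\Lip(a)).
\]
Sum over $j$ and $k$. Since $\sum(\chi'_k)^2=1$ on $h^{-1}K$, the Cauchy--Schwarz inequality shows that the result differs from $\int a\dd\sigma_i$ by at most
\[
\norm{a}_\infty\norm{f_i}_{L^2(h^{-1}K^c)}+C_\eta\Lip(a)\leq(\eta+o(1))\norm{a}_\infty+C_\eta\Lip(a).
\]
Exchanging the two families gives the same bound for $\sigma_i'$. This proves \eqref{eq_sigma}.

\smallskip
\emph{Third step: $\sigma_i$ gives little mass to high frequencies.}
For large $M$, let $b(\xi)$ be equal to $0$ for $|\xi|\leq M$, equal to $1$ for $|\xi|\geq M^2$, and affine in $\log|\xi|$ in between. Then $\Lip(a_lb)\leq C/M$ and $|b\circ h_l^T-b|\leq C/\log M$. Multiply \eqref{eq_paradox} by $b$, integrate, and apply \eqref{eq_sigma} to the functions $a_lb$. We get
\[
\int b\dd\sigma_i\leq C\eta+\frac{C_\eta}M+\frac C{\log M}+o(1).
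\]
So we can fix $M$ such that $\sigma_i\{|\xi|\geq M^2\}\leq C\eta$ for all large $i$.

\smallskip
\emph{Fourth step: proof of \eqref{eq_Tv}.}
For small $v$,
\[
\int e(\xi\cdot v)\dd\sigma_i(\xi)=\Bigl\langle T_vf_i,\ \sum_j\chi_j(\cdot+v)\chi_j\, f_i\Bigr\rangle,
\]
which differs from $\langle T_vf_i,f_i\rangle$ by at most $\eta+C_\eta|v|$. By the third step, there is $\delta>0$ such that $\norm{T_vf_i-f_i}^2\leq C\eta$ for $|v|\leq\delta$ and large $i$.

Any $v$ in a bounded set can be written as $hv'$, with $|v'|\leq\delta$ and $h$ in a compact set. Since $(T_vf)\circ h=T_{v'}(f\circ h)$, we have
\[
\norm{T_vf_i-f_i}\leq\norm{T_{v'}f_i-f_i}+2\norm{f_i\circ h-f_i}.
\]
Letting $i\to\infty$ and then $\eta\to0$ proves \eqref{eq_Tv}.
\end{proof}

\section{Proof of the main theorem: saturated orbit closures}\label{sec_A}

\begin{prop}\label{prop_key}
Let $\boN_i$ and $\boN$ be saturated orbit closures with transverse measures $\tau_i$ and $\tau$, such that $\mu_{\boN_i}\to\mu_\boN$. Assume that $\Per^{-1}(p)$ is connected for $\tau$-almost every $p$. Then $\liminf\lambda_1(\boN_i(q_i))>0$ for any sequence of levels $q_i$.
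\end{prop}

\begin{proof}
Suppose not. Along a subsequence, there are maps $f_i$ satisfying \eqref{eq_almost} and orthogonal to the $G$-invariant ones. We extend them by zero to $\tilde\boH$.

The set $\Per(\tilde\boN)$ is invariant and has positive $\tau$-measure, hence full measure by ergodicity. (For the $\GG$-invariant measure, this is Moore's theorem.) So the open set $\Omega^\circ=\Per(\tilde\boH)$ has full measure and, by connectedness, $\mu_\tau$ is carried by $\tilde\boN$. Lemma \ref{lem_mass} therefore says that $|f_i|^2\mu_{\tau_i}\to\mu_\tau$ vaguely on $\tilde\boH$. With Proposition \ref{prop_leaves}, we deduce that for every box $U\simeq B\times D$,
\begin{equation}\label{eq_vague}
|(f_i)_U|^2\tau_i\to\tau\quad\text{vaguely on }B.
\end{equation}
We write $\varphi_i\sim\psi_i$ on an open set if $\varphi_i-\psi_i$ tends to $0$ in $L^2$ on each of its compact subsets. The measure is $\tau_i$, $\mu_{\tau_i}$ or $\nu_{\tau_i}$, according to the space.

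\smallskip
\emph{First step: for boxes $U$, $U'$ with bases $B$, $B'$, we have $(f_i)_U\sim(f_i)_{U'}$ on $B\cap B'$.}

If $U\cap U'$ contains a point above $p$, it contains a small box whose base is a neighborhood of $p$. The relation then holds near $p$, by Proposition \ref{prop_leaves}. If $\Per^{-1}(p)$ is connected, we join $U$ to $U'$ by a path in this fiber and cover the path by a finite chain of boxes. Again the relation holds near $p$.

So it holds on an open subset of $B\cap B'$ of full $\tau$-measure. In a given compact set, the remaining points form a compact $\tau$-null set. By \eqref{eq_vague}, this set has neighborhoods on which the upper limits of both $L^2$ norms are arbitrarily small. This proves the claim.

\smallskip
\emph{Second step: $f_i$ is almost a function of the periods.}

Take a locally finite Borel partition of $\Omega^\circ$, each piece of which is relatively compact in the base of a box $U$. Put $\varphi_i=(f_i)_U$ on this piece. By the first step and Proposition \ref{prop_leaves},
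\begin{equation}\label{eq_phi}
f_i\sim\varphi_i\circ\Per\quad\text{on }\tilde\boH.
\end{equation}
Every compact subset of $\Omega^\circ$ is covered by the bases of finitely many boxes. Hence the properties of $f_i$ descend to $\Omega^\circ$: we have $|\varphi_i|^2\tau_i\to\tau$ vaguely, $\varphi_i\circ\gamma\sim\gamma\varphi_i$ for $\gamma\in\Gamma$, and $\varphi_i\circ h\sim\varphi_i$ for $h\in G$.

Put $\GG^\circ=\pi^{-1}(\Omega^\circ)$ and $\Phi_i=\varphi_i\circ\pi$. On $\GG^\circ$ we obtain, for $\gamma\in\Gamma$ and $h\in H$,
\begin{equation}\label{eq_Phi}
|\Phi_i|^2\nu_{\tau_i}\to\nu_\tau,\qquad\Phi_i(\gamma\,\cdot)\sim\gamma\Phi_i,\qquad\Phi_i(\cdot\,h)\sim\Phi_i.
\end{equation}

\smallskip
\emph{Third step: for every compact set $K_1\subset\GG^\circ$ and every $\eta>0$, there are equivariant $H$-invariant maps $\bar F_i$ with $\limsup\|\Phi_i-\bar F_i\|_{L^2(K_1)}\leq2C_0\eta$.}

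The measure $\nu_\tau$ is finite on $\Gamma\backslash\GG$ and carried by $\Gamma\backslash\GG^\circ$. So there is a continuous compactly supported function $\theta$ on $\Gamma\backslash\GG^\circ$, equal to $1$ on the image of $K_1$, with $\norm{1-\theta}_{L^2(\nu_\tau)}\leq\eta$. Write $\theta(y)=\sum_\gamma\chi(\gamma y)$ with $\chi\in C_c(\GG^\circ)$, and put
\[
F_i(y)=\sum_{\gamma\in\Gamma}\chi(\gamma y)\,\gamma^{-1}\Phi_i(\gamma y).
\]
This map is exactly equivariant, and it is supported in a fixed compact subset of $\Gamma\backslash\GG^\circ$. On a compact set only finitely many terms are nonzero, so $F_i\sim\theta\Phi_i$ by \eqref{eq_Phi}. It follows that $\norm{F_i}$ is bounded and that, for each $h\in H$,
\[
\norm{F_i(\cdot\,h)-F_i}\to\norm{\theta(\cdot\,h)-\theta}_{L^2(\nu_\tau)}\leq2\eta.
\]
The claim follows from Proposition \ref{prop_ambient} and dominated convergence.

\smallskip
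\emph{Fourth step: conclusion.}

By Lemma \ref{lem_mass}, there is a compact set $K\subset\boH$ whose complement has mass at most $1/100$ for all the measures $\mu_i$ and $|f_i|^2\mu_i$. Let $K_0\subset\tilde\boH$ be a compact set projecting onto $K$. Let $K_1\subset\GG^\circ$ be a compact set meeting each fiber of $\pi$ above $\Per(K_0)$ in a set of Haar measure at least $1$.

Apply the third step to $K_1$. Since $\bar F_i$ is $H$-invariant, it is the lift of a $G$-invariant map on $\Omega$. Pulling this map back by $\Per$ gives an equivariant $G$-invariant map $\bar f_i$ on $\tilde\boN_i$. By \eqref{eq_phi},
\[
\limsup\|f_i-\bar f_i\|_{L^2(K)}\leq C\eta,
\]
where $C$ does not depend on $\eta$. For small $\eta$ and large $i$, this norm is at most $1/10$.

By ergodicity, $|\bar f_i|$ is constant on $\boN_i$, and the last bound shows that this constant is at most $2$. Therefore $\|f_i-\bar f_i\|\leq 1/10+1/10+2/10$. This is impossible, since $f_i$ is a unit vector orthogonal to $\bar f_i$.
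\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_principal}]
A sequence of counterexamples has a convergent subsequence, with a saturated limit. By Lemma \ref{lem_transverse}, Proposition \ref{prop_key} applies to it and gives a contradiction.
\end{proof}

For the next proof we recall \cite[Theorem 1.5]{EFW}. In a stratum, all but finitely many orbit closures have rank one and are defined over a field of degree at most two. Among those of rank one and degree two, all but finitely many have codimension two in one of finitely many orbit closures of rank two.

\begin{proof}[Proof of Theorem \ref{thm_other}]
Enumerate the proper orbit closures of $\boH$. If the theorem fails, there are saturated $\boN_i$, not contained in any of the first $i$ of them, with $\lambda_1(\boN_i(q_i))\to0$. Then $\mu_{\boN_i}\to\mu_\boH$. Since $\boH$ has rank $g\geq3$, for large $i$ either $\boN_i=\boH$, or $\boN_i$ has rank one and is defined over $\Q$. In the second case $\Per(\tilde\boN_i)$ is the orbit of a rational plane. So $\boN_i$ has a transverse measure in both cases, and we contradict Proposition \ref{prop_key}.
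\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_hurwitz}]
Let $Y$ be the space of flat tori of area one with $2g-2$ unordered marked points. The covers with monodromy in $X_{g,n}$ form a connected bundle over $Y$. Measurably it is $Y\times X_{g,n}$, and $G$ acts through a cocycle $c(h,y)$ with values in the mapping class group. This cocycle does not depend on $n$.

A cover with monodromy $S_n$ has no intermediate cover, so its base is the torus of its absolute periods. Hence, after rescaling, the bundle embeds equivariantly as a subset of full measure of a Hurwitz locus.

If the graphs were not expanders, there would be asymptotically invariant unit vectors $v_n\in\ell^2_0(X_{g,n})$, along a subsequence. The functions $f_n(y,x)=v_n(x)$ have zero average, and
\[
\norm{f_n\circ h-f_n}^2=\int_Y\norm{v_n\circ c(h,y)-v_n}^2\dd y\to0
\]
for each $h$, by dominated convergence. This contradicts Theorem \ref{thm_principal}.
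\end{proof}

\section{Holonomy along long segments}\label{sec_hol}

Let $\varpi:L\to\T^2$ be a connected cover of degree $m\geq2$, branched over a finite set $\Xi$ of torsion points. We assume that $\varpi$ is surjective on fundamental groups, i.e., that the lattice of absolute periods of $L$ is $\Z^2$. Then $L$ is a square-tiled surface of genus at least two, and its $G$-orbit is closed. (Its area is $m$ rather than $1$, which plays no role.) From now on, constants may depend on $L$.

For $z\notin\Xi$, let $E_z$ be the Euclidean space of real functions on $\varpi^{-1}(z)$ with zero sum. For $u\in\R^2$, the lifts of the segment from $z$ to $z+u$ define an isometry
\[
P_u(z):E_{z+u}\to E_z.
\]
If the interior of the segment meets $\Xi$, we push the segment slightly to its left. If an endpoint lies in $\Xi$, we put $P_u(z)=0$. These conventions are preserved by affine automorphisms.

For $k\in\Z^2$, the maps $P_u(z)$ and $P_{u+k}(z)$ have the same source and target. Using the Hilbert--Schmidt product, define
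\[
c_{u,k}(z)=\langle P_u(z),P_{u+k}(z)\rangle_\HS,\qquad\bar c(u,k)=\int_{\T^2}c_{u,k}(z)\dd z.
\]
We have $|c_{u,k}|\leq m$. The function $c_{u,k}$ is locally constant outside the segments $\Xi-[0,1]u$ and $\Xi-[0,1](u+k)$. Moreover,
\begin{equation}\label{eq_lip}
|\bar c(u+v,k)-\bar c(u,k)|\leq C(|u|+|k|)|v|.
\end{equation}
Indeed, $c_{u+v,k}(z)=c_{u,k}(z)$ unless $\Xi$ meets one of the two triangles swept out by the segments when their endpoints move by $v$.

The next proposition says that the holonomies along two long segments with the same endpoints are typically uncorrelated.

\begin{prop}\label{prop_zero}
There is $\kappa\in(0,1]$ such that, for all $\rho\geq1$,
\[
\sum_{|k|\leq\rho}\int_{|u|\leq\rho}|\bar c(u,k)|\dd u\leq C\rho^{4-\kappa}.
\]
\end{prop}

The proof combines two known devices. One is to add marked points in order to apply \cite{AG} to the affine action on a surface, as in \cite{JS}. The other is to use the spectral gap to bound circle averages of a Siegel--Veech transform, as in \cite{NRW}.

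\begin{proof}
Let $Z$ be the set of quadruples $y=(y_1,y_1',y_2,y_2')$ of distinct regular points of $L$ such that
\[
\varpi(y_1')-\varpi(y_1)=\varpi(y_2')-\varpi(y_2).
\]
Denote this difference by $\bar u(y)$. Outside a set of real codimension two, $(\varpi(y_1),\varpi(y_2),\bar u)$ makes $Z$ a covering space of $\T^6$ of degree $m^4$. We endow $Z$ with the lift of Lebesgue measure.

We claim that $Z$ is connected. Move in $\T^6$ so that one of the four projected points follows a given path to the vicinity of a point of $\Xi$, while the three others avoid $\Xi$. Make a small loop around this point, and return along the same path. This acts trivially on three of the fibers. On the fourth, it acts by a prescribed conjugate of a local monodromy. Such elements generate the image of the kernel of $\pi_1(\T^2\setminus\Xi)\to\pi_1(\T^2)$. This kernel is transitive on the fiber, because $\pi_1(L)\to\pi_1(\T^2)$ is onto. The claim follows.

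Affine automorphisms of $L$ descend to affine maps of $\T^2$, so they preserve $Z$. Hence the marked surfaces $h\cdot(L;y)$, with $h\in G$ and $y\in Z$, form a connected invariant linear submanifold $\boZ$ of a stratum with four labeled marked points. It is a bundle with fiber $Z$ over the closed orbit of $L$, and has a finite invariant Lebesgue measure. By \cite[Proposition 2.2, Theorem 2.3 and Remark 2.4]{AG}, this measure is ergodic and has a spectral gap. So there is $\kappa\in(0,1]$ such that every $\SO$-invariant $f\in L^2(\boZ)$ of zero average satisfies
\begin{equation}\label{eq_circle}
\Bigl\|\int_{\SO}f\circ(g_ts)\dd s\Bigr\|\leq Ce^{-\kappa t}\norm{f},\qquad t\geq0.
\end{equation}

Extend $P_u(z)$ by zero on constant functions, and let $p_u(y,y')$ be its matrix. For a bounded compactly supported function $\psi$ on $\R^2$, put
\[
K_\psi(y)=\sum_{u\equiv\bar u(y)\ \mathrm{mod}\ \Z^2}\psi(u)\,p_u(y_1,y_1')\,p_u(y_2,y_2').
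\]
This function has zero average on $Z$. Expanding the square gives
\begin{equation}\label{eq_K}
\int_ZK_\psi^2=\sum_{k\in\Z^2}\int_{\R^2}\psi(u)\psi(u+k)\,\bar c(u,k)^2\dd u.
\end{equation}
The formula $\hat\psi(h\cdot(L;y))=K_{\psi\circ h}(y)$ defines a function of zero average on $\boZ$. The map $\psi\mapsto\hat\psi$ commutes with composition by elements of $G$.

Let $\psi_0$ be the indicator function of the disk of radius $4$. By \eqref{eq_K}, $\int K_{\psi_0\circ h}^2\leq C\#\{k:|hk|\leq8\}$. This is integrable on the space of lattices by Siegel's formula, so $\hat\psi_0\in L^2(\boZ)$. Take $e^t=\rho$ and $\psi=\int_{\SO}\psi_0\circ(g_ts)\dd s$. Then $\|\hat\psi\|\leq C\rho^{-\kappa}$, by \eqref{eq_circle}.

On the other hand, $\psi\geq c\rho^{-2}$ on the disk of radius $3\rho$. Apply \eqref{eq_K} to $\psi\circ h$, and integrate over $h$ in a small neighborhood of the identity. Since all terms are nonnegative, we get
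\[
\rho^{-4}\sum_{|k|\leq\rho}\int_{|u|\leq\rho}\bar c(u,k)^2\dd u\leq C\|\hat\psi\|^2\leq C\rho^{-2\kappa}.
\]
The proposition follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of the main theorem: closed orbits}\label{sec_B}

\subsection{Correlations on torsion points}

We keep the notation of Section \ref{sec_hol}. Let $\Lambda$ be a subgroup of finite index of $\SLZ$, acting affinely on $L$ and lifting the linear action on $\T^2$. Let $X_N\subset\T^2$ be the group of $N$-torsion points.

We consider sections $f$ over $X_N$, with $f(x)\in E_x$ for $x\notin\Xi$ and $f(x)=0$ for $x\in\Xi$. Their scalar product is $\langle f,f'\rangle=\E_{x\in X_N}\langle f(x),f'(x)\rangle$. They are functions on $\varpi^{-1}(X_N)$, so $\Lambda$ acts on them by composition. Write $B_R=\{\gamma\in\Lambda:\norm{\gamma}\leq R\}$. The cardinality of this set is comparable to $R^2$.

\begin{prop}\label{prop_corr}
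Let $R=N^{51/50}$ and $\delta=\kappa/400$. If $|f(x)|\leq1$ for all $x\in X_N$, then
\[
\sum_{\gamma\in B_R}\langle f\circ\gamma,f\rangle^2\leq CR^2N^{-\delta}.
\]
\end{prop}

\begin{proof}
We may assume that $N$ is large. Put
\[
\rho=R/N=N^{1/50},\qquad Q=\lfloor N^{1/10}\rfloor,\qquad J=\lfloor\rho^{\kappa/8}\rfloor=\lfloor N^\delta\rfloor.
\]
Let $e_1=(1,0)$. At most $1+2R/|w|$ elements of $B_R$ have a given first column $w$. Hence at most $CR^2/J$ of them satisfy $|\gamma e_1|<R/J$, and we may discard these. In the remaining set $B'$, each first column occurs at most $3J$ times.

\smallskip
\emph{First step: differencing.}
For $w\in\Z^2$ and $x\in X_N$, put
\[
D_w(x)=\bigl\langle f(x),P_{w/N}(x)f(x+w/N)\bigr\rangle\in[-1,1].
\]
The same quantity for $f\circ\gamma$ is $D_{\gamma w}(\gamma x)$, because $\gamma$ maps segments to segments.

Fix $\gamma$, and let $A(x)=(f\circ\gamma)(x)\otimes f(x)$, viewed as an endomorphism of $E_x$. Then $\langle f\circ\gamma,f\rangle=\E_x\tr A(x)$. Identify the fibers along the horizontal segment issued from $x$ by means of the holonomy. Since $(\tr A)^2\leq m\norm{A}_\HS^2$ for every endomorphism, we get
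\begin{align*}
\langle f\circ\gamma,f\rangle^2&\leq m\,\E_x\Bigl\|\frac1J\sum_{i=0}^{J-1}A(x+ie_1/N)\Bigr\|_\HS^2\\
&\leq\frac mJ+\frac{2m}J\sum_{j=1}^{J-1}\bigl|\E_xD_{je_1}(x)D_{j\gamma e_1}(\gamma x)\bigr|.
\end{align*}
Fix $1\leq j<J$ and write $F=D_{je_1}$. It is enough to prove that
\begin{equation}\label{eq_goal}
\Sigma:=\sum_{\gamma\in B'}\bigl|\E_zF(\gamma^{-1}z)D_{j\gamma e_1}(z)\bigr|\leq CR^2/J.
\end{equation}

\smallskip
\emph{Second step: comparing segments with the same endpoints.}
Let $\epsilon_\gamma$ be the sign of the average in \eqref{eq_goal}, and put $u_\gamma=j\gamma e_1/N$. The endpoint $z+u_\gamma$ depends only on $z$ and on the class $\bar w$ of $\gamma e_1$ modulo $N$. Since $|f|\leq1$,
\[
\Sigma\leq\sum_{\bar w\in(\Z/N\Z)^2}\E_z\Bigl\|\sum_{\gamma\in B',\ \gamma e_1\equiv\bar w}\epsilon_\gamma F(\gamma^{-1}z)P_{u_\gamma}(z)\Bigr\|_\HS.
\]

Let $\boP$ be the set of pairs $(\gamma,\gamma')$ of elements of $B'$ with $\gamma e_1\equiv\gamma'e_1$ modulo $N$. Each $\gamma$ is the first entry of at most $CJ\rho^2$ pairs. To a pair we attach $u=u_\gamma$ and $k=u_{\gamma'}-u_\gamma\in\Z^2$. We also attach the residue $s\in\Z/N\Z$ such that
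\[
(\gamma')^{-1}\gamma\equiv\begin{pmatrix}1&s\\0&1\end{pmatrix}\mod N.
\]
Put $F_s(x)=F(x)F(x_1+sx_2,x_2)$. The Cauchy--Schwarz inequality and the change of variables $z=\gamma x$ give
\begin{equation}\label{eq_CS}
\Sigma^2\leq N^2\sum_\boP\bigl|\E_xF_s(x)\,c_{u,k}(\gamma x)\bigr|.
\end{equation}
The point is that there are only $N$ functions $F_s$, while there are more than $N^2$ pairs.

\smallskip
\emph{Third step: Fourier expansion.}
The function $c_{u,k}$ is locally constant outside a bounded number of segments of length at most $J\rho$. A proportion at most $CJ\rho Q^{-1/2}$ of $X_N$ lies within distance $Q^{-1/2}$ of these segments. At the other points, $c_{u,k}$ differs by at most $CQ^{-1/2}$ from its convolution with the product Fej\'er kernel of order $Q$. This convolution has constant term $\bar c(u,k)$, and its other coefficients are bounded by $m$.

Put $\hat F_s(\xi)=\E_xF_s(x)e(\xi\cdot x)$ for $\xi\in(\Z/N\Z)^2$. By \eqref{eq_CS}, $\Sigma^2\leq CN^2(S_0+S_1+S_2)$, where
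\[
S_0=\sum_\boP|\bar c(u,k)|,\qquad S_1=\sum_{0<|\eta|_\infty\leq Q}\ \sum_\boP|\hat F_s(\gamma^T\eta)|,\qquad S_2=J\rho Q^{-1/2}\,\#\boP.
\]
Since $N^2R^2\rho^2=R^4$, the bound \eqref{eq_goal} will follow if each of these terms is at most $CR^2\rho^2J^{-2}$. We will use that $J^8\leq\rho^\kappa\leq N^{1/50}$. For the last term, we have $S_2\leq CR^2\rho^2\cdot J^2N^{-3/100}$, which is sufficient.

\smallskip
\emph{Fourth step: the zero mode.}
Each value of $(u,k)$ comes from at most $9J^2$ pairs, and there are at most $CR^2\rho^2$ such values. The vector $u$ lies in the grid $(j/N)\Z^2$, and $|u|\leq J\rho$, $|k|\leq2J\rho$. We compare the sum over the grid with an integral by means of \eqref{eq_lip}, and apply Proposition \ref{prop_zero} with radius $2J\rho$. This gives
\[
S_0\leq CJ^2\Bigl(N^2(J\rho)^{4-\kappa}+R^2\rho^2\frac{J^2\rho}N\Bigr)\leq CR^2\rho^2\Bigl(J^6\rho^{-\kappa}+\frac{J^4\rho}N\Bigr),
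\]
which is sufficient.

\smallskip
\emph{Fifth step: the nonzero modes.}
Fix $\eta=d\eta_0$, with $d\geq1$ and $\eta_0$ primitive. For $v\in\Z^2$, let $n(v)$ be the number of $\gamma\in B_R$ with $\gamma^T\eta_0=v$. It vanishes unless $0<d|v|\leq2QR$. The transposes of two solutions differ by an integer multiple of a fixed matrix of norm $|v||\eta_0|$. Hence $n(v)\leq1+2R/|v|$, and
\[
\sum_vn(v)^2\leq CQ^2R^2\log N.
\]

Let $r(s,\xi)$ be the number of pairs in $\boP$ with residue $s$ and with $\gamma^T\eta\equiv\xi$ modulo $N$. A class modulo $N$ contains at most $C(Q\rho)^2$ of the vectors $dv$. Therefore
\[
\sum_{s,\xi}r(s,\xi)^2\leq\sum_\xi\Bigl(\sum_sr(s,\xi)\Bigr)^2\leq C(J\rho^2)^2(Q\rho)^2\,Q^2R^2\log N.
\]
By Parseval's identity, $\sum_{s,\xi}|\hat F_s(\xi)|^2\leq N$. We apply the Cauchy--Schwarz inequality, and sum over the $O(Q^2)$ values of $\eta$. We obtain
\[
S_1\leq CJQ^4\rho^3RN^{1/2}\log N\leq CR^2\rho^2\cdot JN^{-1/10}\log N.
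\]
This is again sufficient, and \eqref{eq_goal} is proved.
\end{proof}

\subsection{Proof of Theorem \ref{thm_orbits}}

We may assume that there are infinitely many finite orbits. We may also replace $\Lambda$ by a normal subgroup of finite index. Indeed, the functions invariant under such a subgroup form a representation of a fixed finite group, and these representations have a uniform gap.

So assume that $\Lambda$ fixes a regular point. The derivative is then injective. Choose linear coordinates in which the lattice of absolute periods is $\Z^2$, and let $\varpi:L\to\T^2$ send the fixed point to $0$. Then $\Lambda$ has finite index in $\SLZ$ and $\varpi$ is equivariant. The branch locus is finite and invariant, so it consists of torsion points.

A finite orbit lies above an orbit $O\subset\T^2$ consisting of points of some exact order $N$. We may assume that $N$ is large, so that $O\cap\Xi=\emptyset$. Since $\SLZ$ is transitive on the points of order $N$, we have $\#O\geq cN^2$. Decompose
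\[
\ell^2_0(\varpi^{-1}O)=\ell^2_0(O)\oplus W,
\]
where $W$ is the space of functions with zero sum on each fiber. We will prove a uniform gap on both summands.

Bourgain and Varj\'u \cite{BV} proved that, for a finitely generated Zariski dense subgroup of $\SLZ$, the Cayley graphs of its reductions modulo all integers are expanders. This handles $\ell_0^2(O)$. If $\varpi$ has degree one, then $W=0$ and we are done. Otherwise we are in the setting of Proposition \ref{prop_corr}.

Let $\epsilon=\delta/10$. Convolution by the indicator function of $B_M$ has norm $O(M\log M)$ on $\ell^2(\Lambda)$. This follows by comparison with the corresponding ball in $G$, from Harish-Chandra's bound on the spherical function. Hence we can fix $M$ so large that $B_M$ generates $\Lambda$, and that the uniform probability measure $\omega$ on $B_M$ has norm at most $M^{-1+\epsilon}$ on $\ell^2(\Lambda)$. The measure $\omega$ is symmetric and charges the identity, so its norm on $\ell_0^2(O)$ is at most some $\beta_0<1$ independent of $O$.

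Let $R=N^{51/50}$, $t=\lfloor\log R/\log M\rfloor$ and $\nu=\omega^{*t}$. Then $\nu$ is supported in $B_R$, and $\norm{\nu}_{\ell^2}\leq CR^{-1+\epsilon}$.

Let $f\in W$ be a real eigenvector of $\omega$ with eigenvalue $\beta\geq0$. Extend it by zero to $X_N$, and normalize it by $\E_x|f(x)|^2=1$. Write $f=f'+f''$, where $f'$ is the restriction of $f$ to the fibers on which $|f(x)|\leq N^\epsilon$. Then $f'\in W$, and $\E_x|f''(x)|\leq N^{-\epsilon}$. We have
\[
\beta^t=\sum_\gamma\nu(\gamma)\bigl(\langle f'\circ\gamma,f'\rangle+\langle f'\circ\gamma,f''\rangle+\langle f''\circ\gamma,f\rangle\bigr).
\]
In the last two terms, we replace the sections by their pointwise norms, which are functions on $O$. By the gap on $\ell_0^2(O)$, each of these terms contributes at most $CN^{-\epsilon}+\beta_0^t$. By Proposition \ref{prop_corr} applied to $N^{-\epsilon}f'$, the first term contributes at most
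\[
\norm{\nu}_{\ell^2}\Bigl(\sum_{\gamma\in B_R}\langle f'\circ\gamma,f'\rangle^2\Bigr)^{1/2}\leq CR^\epsilon N^{2\epsilon}N^{-\delta/2}\leq CN^{-\epsilon}.
\]
Hence $\beta^t\leq CN^{-\epsilon}+2\beta_0^t$. Since $t$ is comparable to $\log N$, the eigenvalue $\beta$ is bounded away from $1$ for large $N$. \qed

\medskip

The proof also shows that all but finitely many finite orbits are unions of fibers of the map from $L$ to its torus of absolute periods.

\subsection{Proof of Theorem \ref{thm_three}}

Since $\boM$ has dimension three, it has rank one, and its tangent space meets $\mathcal R$ in a line. We may assume that it contains infinitely many closed orbits. Any infinite family of them is dense in $\boM$, by \cite[Theorem 2.3]{EMM}.

These orbits have the same field of definition as $\boM$, namely that of the plane spanned by the absolute periods \cite{Wri}. Suppose that this field is not $\Q$. By the theorem of \cite{EFW} recalled in Section \ref{sec_A}, infinitely many of them lie in a single orbit closure of rank two and dimension four. Then $\boM$ lies in it as well. This is impossible, because such an orbit closure has no tangent direction in $\mathcal R$. So $\boM$ is defined over $\Q$.

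Label the zeros. This replaces each closed orbit by a finite cover, which can only decrease $\lambda_1$. Every $x\in\boM$ covers its torus of absolute periods, with constant degree. Along the isoperiodic leaf of $x$ in $\boM$, the branch points move by $r_jv$, where $v\in\C$ and the $r_j$ are fixed integers. Their configuration depends only on the class of $v$ in the torus, and new collisions occur for finitely many classes only. There are finitely many covers of given degree and branch locus. It follows that the leaf is the complement $L^*$ of a finite set in a branched cover $L$ of a torus. These surfaces are the modular fibers of \cite{Sch}.

The orbits of $G$ and the leaves span the tangent space, so $G$ is transitive on the set of leaves. Hence $\boM=G\times_\Lambda L^*$, where $\Lambda\subset G$ is the stabilizer of $L^*$. This group preserves the period lattice, so it is discrete. It is a lattice because $\mu_\boM$ is finite. It acts affinely on $L$, with derivative the inclusion in $G$.

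The closed orbits in $\boM$ are the spaces $G/\Lambda_y$, where $y\in L^*$ has a finite orbit and $\Lambda_y$ is its stabilizer. By Theorem \ref{thm_orbits}, the direct sum of the representations $\ell^2_0(\Lambda/\Lambda_y)$ has no almost invariant vector. Since $L^2_0(G/\Lambda)$ has a spectral gap, induction from $\Lambda$ to $G$ preserves this property (see \cite[Chapter III, \S1]{Mar91}, and \cite{Bro} for the geometric formulation). So the representations $L^2_0(G/\Lambda_y)$ have a uniform spectral gap. \qed

\end{document}
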